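\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\subs}[1]{\medskip\refstepcounter{theorem}\noindent{\bf\thetheorem. #1}}

\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bQ{\mathbb Q}
\def\bN{\mathbb N}\def\bP{\mathbb P}\def\bK{\mathbb K}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cJ{\mathcal J}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cT{\mathcal T}
\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\Exp{\mathrm{Exp}}\def\Sl{\mathrm{Sl}}\def\ord{\mathrm{ord}}
\def\ztop{Z^{\mathrm{top}}}\def\al{\alpha}\def\eps{\epsilon}
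\def\ee{\mathbf e}\def\db{\bar\partial}

\title{Slopes of multivariable non-archimedean zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the multivariable Monodromy Conjecture up to translation, for every tuple of polynomials $F$ in any number of variables. Each polar hyperplane of the topological zeta function of $F$, and of its Igusa zeta function at almost every prime, is parallel to a hyperplane in the zero locus of the Bernstein-Sato ideal of $F$. Equivalently, it is parallel to a polar hyperplane of the archimedean zeta function. No assumption is made on the singularities. The proof makes the homology of contact loci into a module by letting arcs collide, and shows that a Koszul complex of this module is acyclic by means of a Cauchy-Riemann equation on a long cylinder.
\end{abstract}

\maketitle
\tableofcontents

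\section{Introduction}

Let $F=(f_1,\ldots,f_r)$ be a tuple of polynomials on $\bC^n$ whose product $f$ is not constant. Let $\mu:Y\to\bC^n$ be a log resolution of $f$ obtained by blowing up an ideal $\mathfrak a$ cosupported in $\{f=0\}$. Denote by $E_i$ the components of $\mu^{-1}\{f=0\}$, by $N_i\in\bN^r$ the vector of orders of $f_1,\ldots,f_r$ along $E_i$, and by $\nu_i-1$ the order of the Jacobian of $\mu$ along $E_i$. Put $E_I^\circ=\bigcap_{i\in I}E_i\setminus\bigcup_{i\notin I}E_i$. The {\it topological zeta function} of $F$ at $x\in\{f=0\}$ is
$$
\ztop_{F,x}(s)=\sum_I\chi(E_I^\circ\cap\mu^{-1}(x))\prod_{i\in I}\frac1{N_i\cdot s+\nu_i},\qquad s\in\bC^r.
$$
Its global version $\ztop_F$ uses $\chi(E_I^\circ)$. If $F$ is defined over a $p$-adic field $\bK$, its {\it Igusa zeta function} is
$$
Z^{\bK}_{F,\Phi}(s)=\int_{\cO_\bK^n}|f_1|^{s_1}\cdots|f_r|^{s_r}\,\Phi\,|dx|.
$$
We take $\Phi$ to be {\it residual}, meaning that it depends only on the reduction of $x$ to the residue field.

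Every $E_i$ gives candidate polar hyperplanes for these functions, and most candidates cancel. The Monodromy Conjecture of Igusa and Denef-Loeser \cite{DL92}, extended to tuples in \cite{Ni,Bud15}, predicts which ones can survive. Let $Z(B_F)\subset\bC^r$ be the zero locus of the Bernstein-Sato ideal, and let $S(F)\subset(\bC^*)^r$ be the monodromy support. By \cite{BVWZ}, $S(F)=\Exp(Z(B_F))$, where $\Exp(s)=(e^{2\pi is_j})_j$. The strong form of the conjecture says that a polar hyperplane $H$ of $\ztop_{F,x}$ lies in $Z(B_F)$. The weak form says that $\Exp(H)\subset S(F)$.

The conjecture is known for plane curves \cite{Loe88,Ni,Tan} and for hyperplane arrangements \cite{BMT,Bud15,DY,Wu}, among other classes. For arbitrary singularities it is known for special poles: those of high order \cite{Tan,Est}, and the remarkable poles \cite{BSZ26}.

A hyperplane $\{c\cdot s+c_0=0\}$ is determined by its {\it slope} $[c]\in\bP^{r-1}$ and its position. Both forms of the conjecture make the same prediction about slopes. The question of describing the $p$-adic slopes geometrically goes back to Loeser \cite{Loe89}, who studied it under finiteness assumptions on $F$. The archimedean slopes are completely understood:

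\begin{theorem}\label{thmKnown}
{\rm(Brian\c con-Maisonobe-Merle \cite{BMM}, Maisonobe \cite{Mai}, Budur-van der Veer-Wu-Zhou \cite{BVWZ}, Budur-Shi-Zuo \cite[Theorem 1.5]{BSZ}.)}
Restrict $F$ to a small ball $X$ around $x\in\{f=0\}$. Let $W^\sharp_F\subset T^*X\times\bC^r$ be the closure of
$$\textstyle\{(y,\sum_js_j\,d\log f_j(y),s)\mid f(y)\ne0\}.$$
The projection to $\bC^r$ of $W_F^\sharp\cap\{f=0\}$ is a finite union of hyperplanes $\{c\cdot s=0\}$ with $c\in\bN^r$. The set of their slopes equals the set of slopes of each of the following:
\begin{enumerate}[label=(\alph*)]
\item the hyperplanes in $Z(B_F)$,
\item the components $\{t^c=\mathrm{const}\}$ of $S(F)$,
\item the polar hyperplanes of the archimedean zeta function $|f_1|^{2s_1}\cdots|f_r|^{2s_r}$.
\end{enumerate}
\end{theorem}

We denote this set by $\Sl(F,x)$, and its union over all $x$ by $\Sl(F)$.

\subs{Main results.}
We prove the prediction about slopes for all $F$.

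\begin{theorem}\label{thmMain}
Let $F$ be any tuple of polynomials on $\bC^n$ with non-constant product.
\begin{enumerate}
\item Every polar hyperplane of $\ztop_{F,x}$ has its slope in $\Sl(F,x)$. Every polar hyperplane of $\ztop_F$ has its slope in $\Sl(F)$.
\item Let $F$ be defined over a number field $k$. For all but finitely many primes $\mathfrak p$ of $k$, all finite extensions $\bK$ of $k_{\mathfrak p}$, and all residual $\Phi$, every polar hyperplane of $Z^\bK_{F,\Phi}$ has its slope in $\Sl(F)$.
\end{enumerate}
\end{theorem}

Thus the contributions of all divisors whose direction is not seen by the Bernstein-Sato ideal cancel, and every non-archimedean slope is an archimedean slope. We do not determine the position of a polar hyperplane, so we do not prove the Monodromy Conjecture itself. For $r=1$ the theorem is empty. We also do not treat character twists, or poles in the Grothendieck ring of varieties.

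As in \cite{BSZ}, we specialize $F$ to products of generic powers of the $f_j$. This reduces the theorem to a pair $F=(f_1,f_2)$ of polynomials with the same zero locus, and to $x=0$. Let $A_m$ be the Borel-Moore homology of the locus of jets at $0$ along which $F$ has order $m\in\bN^2_{>0}$, and put $A=\bigoplus_mA_m$. Colliding a given arc with the family of arcs transversal to $E_i$ defines commuting operators $w_i:A_m\to A_{m+N_i}$. The cancellation comes from the following fact.

\begin{theorem}\label{thmFG}
Let $F$ be such a pair, and let $c\in\bN^2_{>0}$ with $[c]\notin\Sl(F,0)$. For a suitable log resolution, $A$ is a finitely generated module over $\bQ[\,w_i\mid[N_i]\ne[c]\,]$.
\end{theorem}

This in turn follows from the acyclicity of a Koszul complex, Theorem \ref{thmVan}. The motivation comes from Floer theory. The arc-Floer conjecture of \cite{BFLN} suggests viewing $A_m$ as the Floer homology of a product of powers of two commuting monodromies. Collision then corresponds to the pair-of-pants product, and Theorem \ref{thmVan} to the invertibility of Seidel's element \cite{Sei}. The proof uses neither Floer theory nor that conjecture. It borrows the idea of colliding points from factorization \cite{BD}, the filtration of contact loci from \cite{BFLN}, the shape of the leading terms of the product from \cite{GP}, and finite-dimensional approximation from Leray-Schauder theory in the form used in \cite{BF}.

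\subs{Application: the Monodromy Conjecture up to torsion.}
Let $N$ be the least common multiple of the numbers $\gcd(N_{i,1},\ldots,N_{i,r})$. For $b\in\bN^r_{>0}$ write $f^b=\prod_jf_j^{b_j}$.

\begin{corollary}\label{corMC}$\;$
\begin{enumerate}
\item If $H$ is a polar hyperplane of $\ztop_{F,x}$, then $\Exp(H)$ is a torsion translate of a component of $S(F)$. If $N=1$, then $\Exp(H)\subset S(F)$.
\item For every $b\in\bN^r_{>0}$ and every pole $s_0$ of $\ztop_{f^b,x}$, the number $e^{2\pi is_0}$ is the product of a monodromy eigenvalue of $f^b$ and a root of unity whose order divides a power of $N$.
\end{enumerate}
\end{corollary}

So the one-variable conjecture holds for all the polynomials $f^b$ away from a finite set of primes which does not depend on $b$.

\subs{Layout.}
Section \ref{secPre} collects preliminaries. Section \ref{secCol} constructs the module $A$ and its Koszul complexes. Section \ref{secZero} treats the Koszul complex in degree zero, and Section \ref{secVan} transports the result to other degrees. The statements above are proved in Section \ref{secZeta}. Section \ref{secEx} contains examples.

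\section{Preliminaries}\label{secPre}

Operations on vectors are componentwise. For a scalar $t$ and a vector $m$ we write $t^m=(t^{m_j})_j$. Monomials in several variables are written in the same way, as in $T^m=\prod_jT_j^{m_j}$.

\subs{Contact loci.}
For $m\in\bN^r$ and $\ell\gg0$ let
$$\cX_m=\{\xi\in(\bC[t]/t^\ell)^n\mid\ord_tF(\xi)=m\},\qquad\cX_{m,x}=\cX_m\cap\{\xi(0)=x\}.$$
By a {\it trace} we mean one of the following two invariants $[V]$ of a variety $V$.
\begin{itemize}
\item[(W)] For a real number $q>1$, put $[V]=\sum(-1)^j\dim\mathrm{gr}^W_wH^j_c(V)\,q^{w/2}$.
\item[(G)] If $F$ and $x$ are defined over $k\subset\bC$ and $g\in\mathrm{Gal}(\bar k/k)$, let $[V]$ be the alternating trace of $g$ on $H^*_c(V_{\bar k},\bQ_l)$. In this case resolutions and their components $E_i$ are taken over $k$. We never use that $E_i(\bC)$ is connected.
\end{itemize}
In both cases $q=[\mathbb A^1]$. The change of variables formula \cite{DL99} gives, for any log resolution,
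\begin{equation}\label{eqZ}
Z_{F,x}(T):=\sum_m[\cX_{m,x}]\,q^{-n\ell}\,T^m=q^{-n}\sum_I[E_I^\circ\cap\mu^{-1}(x)]\prod_{i\in I}\frac{(q-1)q^{-\nu_i}T^{N_i}}{1-q^{-\nu_i}T^{N_i}}.
\end{equation}

\subs{A gradient inequality.}
From here to the end of Section \ref{secVan}, $F=(f_1,f_2)$ is a pair of polynomials with the same zero locus, which contains $0$. So all $N_i$ lie in $\bN^2_{>0}$. The next lemma is the only place in these sections where we use the description of $\Sl(F,0)$.

\begin{lemma}\label{lemGrad}
Let $\Gamma\subset\bR_{>0}^2\cup\{0\}$ be a closed convex cone containing no slope in $\Sl(F,0)$. There are $\rho>0$, $0<\delta<1$, and a cone $\Gamma'$ containing $\Gamma\setminus\{0\}$ in its interior, with the following property. On the set
$$\{x\mid |x|\le\rho,\ f(x)\ne0,\ -\log|F(x)|\in\Gamma'\},$$
the map $d\log F(x):\bC^n\to\bC^2$ has a continuous right inverse $\sigma(x)$ with $\|\sigma(x)\|\le|f_1(x)|^\delta$.
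\end{lemma}
\begin{proof}
Take $\Gamma'$ closed, with rational edges, and containing no slope. Take $\rho$ so small that Theorem \ref{thmKnown} applies near the closed ball. The set in the statement is semialgebraic. We claim that $\min_{|s|=1}|s\cdot d\log F(x)|$ tends to $\infty$ on it as $f_1(x)\to0$.

Otherwise, curve selection gives real analytic arcs $x(u),s(u)$ with $f(x(0))=0$ and $|s(0)|=1$, such that the covector $s(u)\cdot d\log F(x(u))$ has a limit as $u\to0^+$. By Theorem \ref{thmKnown}, $s(0)\cdot c=0$ for some slope $c$. The vector $m=\ord_uF(x(u))$ lies in $\Gamma'$. The value of the covector on $x'(u)$ is bounded and equals $s(0)\cdot m/u+O(1)$. Hence $s(0)\cdot m=0$ and $[m]=[c]$, a contradiction.

By the \L ojasiewicz inequality, after shrinking $\rho$ the minimum is at least $|f_1|^{-\delta}$ for some $\delta$. Let $\sigma$ be the right inverse with image orthogonal to the kernel.
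\end{proof}

\subs{Chains.}
For a locally compact semialgebraic set $V$, let $V^+$ be its one-point compactification, and let $C_*(V)$ be the complex of reduced rational singular chains of $V^+$. Its homology $H_*(V)$ is Borel-Moore homology. The shuffle product $C_*(V)\otimes C_*(V')\to C_*(V\times V')$ is strictly associative and graded commutative.

When only semialgebraic maps are involved, we may use semialgebraic Borel-Moore chains instead. These can also be restricted to open sets and pulled back along submersions with complex fibers. The two complexes are connected, through semialgebraic singular chains, by quasi-isomorphisms compatible with products and closed embeddings. We omit shifts of homological degree.

\begin{lemma}\label{lemCone}
Let $V\to B$ be a semialgebraic map, with $B\subset\bR^k$ compact and star-shaped about $0$. Suppose that it is topologically trivial over each half-open segment $(0,b]$. Then the inclusion of the fiber $V_0$ induces an isomorphism $H_*(V_0)\simeq H_*(V)$.
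\end{lemma}
\begin{proof}
The fibers of the map from $V\setminus V_0$ to the sphere of directions are products with a factor $(0,1]$. They have no compactly supported cohomology, and hence neither does $V\setminus V_0$.
\end{proof}

\section{Collisions of arcs}\label{secCol}

\subs{Koszul complexes.}
Give the {\it base point} $0\in\bC$ a degree $m\in\bN^2_{>0}$, and give further points $a_j\in\bC$ degrees $d_j\in\bN^2_{>0}$. These {\it marked points} may coincide. Put
$$\textstyle P=t^m\prod_j(t-a_j)^{d_j},\qquad D=t^\ell\prod_j(t-a_j)^\ell.$$
A {\it multijet} is an element $\xi\in(\bC[t]/D)^n$. It is a {\it contact multijet} if $\xi(0)=0$ and $F(\xi)=PU$ for a pair of units $U$. The values of $U$ at the marked points are well defined, and they depend continuously on the points and on $\xi$.

The level $\ell$ is always large compared with the sum of the degrees. Raising it at one marked point replaces each space below by an affine bundle over it. We identify the resulting homology groups by pullback.

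Fix semialgebraic paths $a_j(\al_j)$, with $0\le\al_j<1$ and $1\le j\le p$. We require that they leave $0$ in distinct directions, are otherwise disjoint, and are numbered in cyclic order. Fix a local coordinate at $a_j$ for $\al_j>0$. For $\al_j>0$, the Chinese remainder theorem splits off the jet at $a_j$ as a factor $\cX_{d_j}$. We use this splitting to extend the family to $\al_j=1$, where we call the point $a_j$ {\it detached}.

For $J\subset\{1,\ldots,p\}$, the contact multijets for the points $a_j$, $j\in J$, thus form a space $\cJ_J(m)$ over $[0,1]^J$, and
\begin{equation}\label{eqFaces}
\cJ_J(m)|_{\al_j=0}=\cJ_{J\setminus j}(m+d_j),\qquad
\cJ_J(m)|_{\al_j>0}=(0,1]\times\cJ_{J\setminus j}(m)\times\cX_{d_j}.
\end{equation}
The {\it standard paths} are the rays $a_j=e^{i\theta_j}\al_j/(1-\al_j)$, where $-\pi/2<\theta_1<\dots<\theta_p<\pi/2$, with local coordinates $t/a_j-1$. For them we replace $t-a_j$ in $P$ and $D$ by
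$$l_j(t)=\al_j-(1-\al_j)e^{-i\theta_j}t,$$
which equals $1$ when $a_j$ is detached. Paths are standard unless stated otherwise.

\begin{definition}
Let $z_j\in C_*(\cX_{d_j})$ be cycles of even dimension. The {\it Koszul complex} is
$$\textstyle K(m;z_1,\ldots,z_p)=\bigoplus_JC_*(\cJ_J(m)).$$
Its differential is the boundary plus the alternating sum of the maps $C_*(\cJ_{J\setminus j})\to C_*(\cJ_J)$ which send a chain $y$ to $y\times z_j$, placed on the face $\al_j=1$. We write $HK$ for its homology.
\end{definition}

The terms with $p\in J$ form a subcomplex. By (\ref{eqFaces}), it is quasi-isomorphic to its part over $\al_p=0$. So there is a long exact sequence
\begin{equation}\label{eqLES}
\to HK(m;z_1,\ldots,z_p)\to HK(m;z_1,\ldots,z_{p-1})\xrightarrow{z_p}HK(m+d_p;z_1,\ldots,z_{p-1})\to
\end{equation}
which defines the map $z_p$. Using one more path, in a small sector between the last path and the first, every even class $z\in H_*(\cX_d)$ acts in this way on $\bigoplus_mHK(m;z_1,\ldots,z_p)$. For $p=0$ this is an action on $A=\bigoplus_mH_*(\cX_{m,0})$. Omitting the condition $\xi(0)=0$ gives a product on $\bigoplus_dH_*(\cX_d)$.

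\begin{lemma}\label{lemMod}$\;$
\begin{enumerate}
\item The actions of $z$ and $z'$ commute, and their composite is the action of $zz'$. The sequence (\ref{eqLES}) is linear for these actions, and its map $z_p$ is the action of $z_p$.
\item Each $z_j^{2^p}$, $1\le j\le p$, acts as zero on $HK(m;z_1,\ldots,z_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let two extra points $a,a'$ range over a small closed convex sector $S$, and form the Koszul complex of the total family over $S^2$. By Lemma \ref{lemCone}, its homology is that of the fiber over $(0,0)$. The set where $0,a,a'$ are distinct is connected, so the class of $y\times z\times z'$ does not depend on the point of this set over which it is placed. Letting first $a\to0$, or first $a'\to0$, or first $a'\to a$, identifies this class with $z'(zy)$, $z(z'y)$, and $(zz')y$, respectively.

The construction of the action preserves the subcomplex which defines (\ref{eqLES}). The last path can be moved into the sector without crossing the others. This proves (1).

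By (\ref{eqLES}), $z_p^2$ kills $HK(m;z_1,\ldots,z_p)$, and the exponent needed for an earlier $z_j$ at most doubles on passing from $p-1$ to $p$. This proves (2).
\end{proof}

\subs{Leading terms.}
In this subsection we first omit the condition $\xi(0)=0$. We also allow $m=0$, in which case the factor $t^\ell$ of $D$ is replaced by $t$.

A polynomial representing a contact multijet lifts, near the marked points, to a map $y$ with values in $Y$. Each marked point then has a {\it contact vector} $(\ord\,y^*E_i)_i$. The sum $k$ of these vectors over the distinct marked points is the {\it total contact vector}, and $\sum_ik_i\,\ord_{E_i}\mathfrak a$ is the {\it weight}. Let $\cC_k$ be the set of single jets with contact vector $k$. Let $h_i$ be the canonical section of $\cO_Y(E_i)$.

Assign contact vectors $k^0$ to the base point and $k^j$ to $a_j$, compatible with the degrees. Put $p_i=t^{k_i^0}\prod_jl_j^{k^j_i}$. Let $\cY\subset\cJ_J$ be the set where the contact vectors are the assigned ones, added up when points coincide. Put
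$$\cT=\{(\al,y_0,\lambda)\mid\al\in[0,1]^J,\ y_0\in Y,\ 0\ne\lambda_i\in\cO_Y(E_i)|_{y_0},\ h_i(y_0)=p_i(0)\lambda_i\text{ for all }i\}.$$
Setting $y_0=y(0)$ and $\lambda_i=(h_i(y)/p_i)(0)$ defines a map $\cY\to\cT$. Both $\xi(0)$ and $U(0)$ are pulled back from $\cT$.

\begin{lemma}\label{lemStrata}$\;$
\begin{enumerate}
\item The weight is upper semicontinuous on $\cJ_J$. On each level set, the total contact vector is locally constant. The set $\cY$ is closed in a level set.
\item The map $\cY\to\cT$ is a submersion with complex fibers. Over $\al=0$, pullback along it is an isomorphism on homology, also after restricting to a closed semialgebraic subset of $\cT$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g_0,\ldots,g_u$ generate $\mathfrak a$, so that $Y\subset\bC^n\times\bP^u$. Work near one marked point of a given configuration, and represent multijets by polynomials. The common zeros of the $g_a(\xi)$ near this point are marked points. Let $Q$ be the monic polynomial which records them with multiplicity. Its degree is the local contribution to the weight, and the lift is $[g_0(\xi)/Q:\dots:g_u(\xi)/Q]$. In particular, the multijet determines the lift modulo $D/Q$, so the map to $\cT$ is well defined.

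Along a convergent sequence of multijets, any limit of the polynomials $Q$ divides the polynomial $Q$ of the limit. This gives semicontinuity. When the weight is constant the two polynomials agree, so the lifts converge. This proves (1).

For (2), let the $a_j$ vary in $\bC$. Let $\tilde\cY$ be the space of maps $y:\mathrm{Spec}\,\bC[t]/D\to Y$ for which $h_i(y)$ is $p_i$ times a unit. Normal crossing coordinates show that $\tilde\cY$ is a manifold and that $\tilde\cY\to\cT$ is a submersion. Composition with $\mu$ gives a surjection $\tilde\cY\to\cY$. The kernel of its differential is the kernel of the Jacobian matrix of $\mu$ on $(\bC[t]/D)^n$, which has constant dimension $\sum_ik_i(\nu_i-1)$. By the proof of (1), this surjection has continuous local sections. The constant rank theorem now shows that $\cY$ is a manifold and that $\tilde\cY\to\cY$ is a submersion. Hence $\cY\to\cT$ is a submersion too.

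When all the points coincide, the fibers of $\tilde\cY\to\cT$ are affine spaces. So are the fibers of $\tilde\cY\to\cY$, by \cite[Lemma 3.4]{DL99}. This gives the last claim.
\end{proof}

Filter all these spaces by the closed sets on which the weight is at least a given number. Let $\ee_i$ be the $i$-th unit vector. A cycle $z$ on $\cX_{eN_i}$ {\it has leading term} $\cC_{e\ee_i}$ if it is supported in weights at least that of $e\ee_i$, and restricts to the fundamental cycle of $\cC_{e\ee_i}$ in that weight. Define
$$w_i=[\,\overline{\cC_{\ee_i}}\,],$$
an algebraic cycle on $\cX_{N_i}$ of dimension $n\ell-\nu_i$.

\begin{lemma}\label{lemLead}
Let $z$ have leading term $\cC_{e\ee_i}$. Its action is filtered, and on graded pieces it gives maps $H_*(\cC_k)\to H_*(\cC_{k+e\ee_i})$. If $k_i>0$, this map is an isomorphism and preserves fundamental classes. It remains an isomorphism after imposing a closed semialgebraic condition on $(\xi(0),U(0))$. In particular, $w_i^e$ is represented by a cycle with leading term $\cC_{e\ee_i}$.
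\end{lemma}
\begin{proof}
Weights and contact vectors add in (\ref{eqFaces}), which gives the first claim. Apply Lemma \ref{lemStrata} with $k^0=k$ and one further point with contact vector $e\ee_i$. Since $k_i>0$, none of the numbers $p_{i'}(0)$ depends on $\al$. So $\cT=[0,1]\times\cT_0$. For a cycle $y$ on $\cT_0$, the pullback of $[0,1]\times y$ is a homology between the pullback of $y$ to $\cC_{k+e\ee_i}$ and the product of $[\cC_{e\ee_i}]$ with the pullback of $y$ to $\cC_k$. Both pullbacks are isomorphisms on homology.
\end{proof}

\begin{proposition}\label{propFG}
The module $A$ is finitely generated over the polynomial ring $\bQ[w]$ on all the $w_i$. Normalize $A_m=H_*(\cX_{m,0})(-n\ell)$. Then $w_i:A_m(-\nu_i)\to A_{m+N_i}$ is a morphism of mixed Hodge structures. In case {\rm(G)} it is also Galois equivariant after tensoring with $\bQ_l$.
\end{proposition}
\begin{proof}
The proof of Lemma \ref{lemMod} (1) applies to the graded pieces as well. So the $w_i$ commute on $\bigoplus_{k\neq0}H_*(\cC_k\cap\{\xi(0)=0\})$. By Lemma \ref{lemLead}, this module is generated by the finitely many summands with all $k_i\le1$. The associated graded module of $A$ is a subquotient of it, and the filtration on each $A_m$ is finite. Hence $A$ is finitely generated.

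Let one extra point range over $\mathbb A^1$. This gives an algebraic family which is $\mathbb G_m\times\cX_{m,0}\times\cX_{N_i}$ over $\mathbb G_m$, and has fiber $\cX_{m+N_i,0}$ over $0$. Up to sign, $w_iy$ is the image of $[\bR_{>0}]\times y\times w_i$ under the boundary map. The class $[\bR_{>0}]$ spans $H_1(\mathbb G_m)=\bQ(0)$, so the second claim follows.
\end{proof}

\section{The Koszul complex in degree zero}\label{secZero}

Fix a primitive vector $c\in\bN^2_{>0}$. Choose the resolution so that $\phi=f_1^{c_2}/f_2^{c_1}$ is a morphism $Y\to\bP^1$. Let $E_1,\ldots,E_p$ be the divisors with $N_j=n_jc$ for some integer $n_j$. On every other $E_i$, the function $\phi$ is identically $0$ or $\infty$. Put $e=4^p$. For $1\le j\le p$, let $z_j$ be a cycle representing $w_j^e$ with leading term $\cC_{e\ee_j}$, and put $d_j=eN_j$.

For $M>1$ define the compact set
$$\Theta=\{u\in(\bC^*)^2\mid M^{-1}\le|u_1|^{1/c_1}\le M,\ \ M^{-1}\le|u_1^{c_2}/u_2^{c_1}|\le M\}.$$
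Given $\rho,\eps>0$, let $\cJ_J(0)$ be the space of multijets modulo $t\prod_{j\in J}l_j^\ell$, together with jets in $\cX_{d_j}$ at the detached points, such that
$$\textstyle F(\xi)=U\prod_{j\in J}l_j^{d_j}\ \text{ for a pair of units }U,\qquad|\xi(0)|\le\rho,\qquad U(0)\in\eps^c\,\Theta.$$
Its face $\al_j=1$ is $\cJ_{J\setminus j}(0)\times\cX_{d_j}$. So the complex $K(0;z_1,\ldots,z_p)$ is defined as before. Note that $\cJ_\emptyset(0)$ is a compact subset of $\bC^n$.

\begin{proposition}\label{propZero}
Choose $\rho$ outside a finite set, then $M$ outside a finite set, and then $\eps$ small enough. Then $K(0;z_1,\ldots,z_p)$ is acyclic.
\end{proposition}
\begin{proof}
{\it Step 1.} We check that Lemma \ref{lemCone} applies to $\cJ_J(0)\to[0,1]^J$. If some $\al_j$ vanishes on a segment, the base point has positive degree proportional to $c$. Rescaling $t$ in the jet at the base point then trivializes the family. If no $\al_j$ vanishes, the fiber is
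$$\textstyle\{x\mid|x|\le\rho,\ F(x)\in\eps'^{\,c}\,\Theta\}\times\prod_j\cX_{d_j}$$
for some $0<\eps'\le\eps$. For small $\eps$ this family is trivial, by Hardt's semialgebraic triviality theorem. The same reasoning applies to the graded pieces, and to the spaces $\cY_J$ and $\cT_J$ below.

Filter the term indexed by $J$ by the weight minus the weight of $e\sum_{j\in J}\ee_j$. This is a finite filtration of the complex. By Lemma \ref{lemStrata} (1), the graded complex splits according to
$$\textstyle k'=k-e\sum_{j\in J}\ee_j,$$
where $k$ is the total contact vector. We show that each summand is acyclic.

{\it Step 2.} Suppose that $k'\ne0$. Since $\sum_ik'_iN_i=0$, the vector $k'$ has a negative entry and a positive entry $k'_i$. The terms for which $k$ has a negative entry vanish; among them are $J=\emptyset$ and $J=\{i\}$. By Step 1, each other term has the homology of the subset of $\cC_k$ given by the conditions on $\xi(0)$ and $U(0)$. These conditions force $\phi(y(0))\in\bC^*$. So all terms have zero homology unless $1\le i\le p$. In that case Lemma \ref{lemLead} shows that $z_i$ maps the term $J$ quasi-isomorphically to the term $J\cup i$, for every $J\not\ni i$. Hence the summand is acyclic.

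{\it Step 3.} Suppose that $k'=0$. Let $\cY_J\to\cT_J$ be the map of Lemma \ref{lemStrata} for $k^0=0$ and $k^j=e\ee_j$, with the conditions on $\xi(0)$ and $U(0)$ imposed. Pull back chains from $\cT_J$ to $\cY_J$, and include them in the graded piece. This commutes with the Koszul differentials. It is a quasi-isomorphism for each $J$, because it is one over $\al=0$.

The space $\cT_J$ is the face $\{\al_j=1\text{ for }j\notin J\}$ of $\cT=\cT_{\{1,\ldots,p\}}$, and the Koszul differentials are the inclusions of faces. So the summand computes the homology of the complement $\cT^\circ=\cT\cap\{\text{all }\al_j<1\}$ of these faces.

{\it Step 4.} Choose Hermitian metrics on the $\cO_Y(E_j)$. In the real oriented blow-up of $Y$ along $E_1,\ldots,E_p$, consider the compact set
$$B=\{|\mu|\le\rho,\ M^{-1}\le|\phi|\le M\}.$$
It meets no other $E_i$. On $B$, the function $v=|f_1|^{1/c_1}$ equals $\gamma\prod_j|h_j|^{n_j}$ with $\gamma$ continuous and positive. If $p=0$, then $v$ is bounded away from $0$, and $\cT^\circ$ is empty for small $\eps$. Assume $p\ge1$.

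The equations of $\cT$ are $h_j(y_0)=\al_j^e\lambda_j$. Recording $y_0$, the directions of the $\lambda_j$, and $\varrho_j=|\lambda_j|$ gives
$$\textstyle\cT^\circ=\{(b,\varrho)\in B\times\bR^p_{>0}\mid\varrho_j>|h_j(b)|,\ \ \eps/M\le\gamma(b)\prod_j\varrho_j^{n_j}\le\eps M\}.$$
This is open in a trivial bundle over $B$ with fiber $\bR^{p-1}\times[0,1]$. If $v(b)<\eps/M$, the fiber of $\cT^\circ$ is an open simplex times $[0,1]$, and its inclusion is an isomorphism on $H^*_c$. Otherwise the fiber is empty or an open simplex times $(0,1]$, and has no $H_c^*$. So, up to a shift,
$$H^*_c(\cT^\circ)=H^*_c(\{v<\eps/M\})=H^*(\{v\le\eps/M\},\{v=\eps/M\}).$$
For generic $\rho$ and $M$, the set $B$ is a manifold with corners, and $\{v=0\}$ is a union of boundary faces. Removing these faces does not change the homotopy type of $\{v\le\eps/M\}$. By Hardt's theorem, what remains retracts to $\{v=\eps/M\}$ for small $\eps$. So the last group vanishes.
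\end{proof}

\section{The vanishing theorem}\label{secVan}

We keep $c$, the resolution, and the cycles $w_j,z_j$ of Section \ref{secZero}.

\begin{theorem}\label{thmVan}
Let $m\in\bN^2_{>0}$. If the closed cone $\Gamma$ spanned by $m$ and $c$ contains no slope in $\Sl(F,0)$, then $K(m;w_1,\ldots,w_p)$ is acyclic.
\end{theorem}

Write
$$K_-=K(m;w_1,\ldots,w_p),\quad K_+=K(0;z_1,\ldots,z_p),\quad K=K(m;w_1,\ldots,w_p,z_1,\ldots,z_p).$$
The paths for $K$ are specified in \ref{subCyl}. By Lemma \ref{lemMod} (2), each $z_j=w_j^{4^p}$ acts as zero on the homology of the complex formed with the preceding cycles. Hence (\ref{eqLES}) shows that
\begin{equation}\label{eqOnto}
H(K)\to H(K_-)\ \text{ is surjective.}
\end{equation}
We will show that, after a slight thickening, this map factors through the homology of $K_-\otimes K_+$, which vanishes by Proposition \ref{propZero}. To do so we extend a multijet to a map on a long cylinder, and read off one multijet at each end.

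\subs{Thickenings and choices.}\label{subThick}
Let $\cJ$ be one of the spaces defining $K_-$ or $K_+$. Let $\cE$ be the vector bundle of all multijets over the same cube, including the jets at detached points. Let $\bar\cJ\subset\cE$ be the closed set obtained by dropping the requirement that $U$ be a unit, also at the detached points.

Choose continuous semialgebraic functions $\psi,\omega:\cE\to[0,\infty)$ such that $\omega$ tends to $0$ at infinity and
$$\bar\cJ=\{\psi=0\},\qquad\cJ=\{\psi=0,\ \omega>0\}.$$
Fix such functions for each detached factor as well. By Tietze's theorem and induction on the dimension of the cube, we can arrange that on each face $\al_j=1$ the function $\psi$ is the maximum, and $\omega$ the minimum, of the functions on the two factors. For $\cJ_\emptyset(0)\subset\bC^n$ take $\omega(x)=1/(1+|x|)$, and let $\psi$ be the minimum of $1$ and the distance to $\cJ_\emptyset(0)$.

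For $\kappa,\eta>0$ put $\cN=\{\psi\le\eta,\ \omega>\kappa\}$. There are collapse maps $\cJ^+\to\cN^+$, and compatible face maps $\cN^+_{J\setminus j}\wedge\cX^+\to\cN^+_J$, where $\cX$ is the detached factor. So the spaces $\cN$ define Koszul complexes $\tilde K_\pm$ with chain maps $\iota:K_\pm\to\tilde K_\pm$. Continuity of compactly supported cohomology gives
\begin{equation}\label{eqLim}
H^*(K_\pm)=\varinjlim_{\kappa\to0}\ \varinjlim_{\eta\to0}H^*(\tilde K_\pm).
\end{equation}
For small $\kappa,\eta$, the space $\cN_\emptyset$ of $\tilde K_+$ is compact. The degree of its $0$-chains defines a cocycle $\deg:\tilde K_+\to\bQ$, compatible with the limit.

Suppose that $0\ne\mathbf y\in H(K_-)$. We make the following choices, in this order.
\begin{enumerate}[label=(\roman*)]
\item By (\ref{eqLim}), choose $\kappa_-,\eta_-$ with $\iota(\mathbf y)\ne0$.
\item Choose a generic $\rho$ for which Lemma \ref{lemGrad} holds for $\Gamma$. Choose a generic $M$ so large that $U(0)$ lies in the interior of $\Theta$ on the compact sets $\cJ_I(m)\cap\{\omega\ge\kappa_-\}$.
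\item Choose $\eps$ small enough for Proposition \ref{propZero}, and for (\ref{eqV}) and (\ref{eqG}) below.
\item By (\ref{eqLim}) and Proposition \ref{propZero}, choose $\kappa_+<1/(2+\rho)$ and $\eta_+<1$ such that $\deg$ vanishes on $H(\tilde K_+)$.
\item Choose $R\ge\eps^{-2}$ very large.
\end{enumerate}
Constants implied by $O$ and $\asymp$ do not depend on $\eps$, $R$, or the marked points. The symbol $o(1)$ refers to $R\to\infty$ with the other choices fixed.

\subs{The cylinder.}\label{subCyl}
On $\bC^*$, with coordinate $t$ and base point $t=1$, put
$$t_+=(t-1)/R,\qquad t_-=(t^{-1}-1)/R.$$
We form $K$ using the standard paths in the coordinate $t_-$ for the $w_i$, and the standard paths in the coordinate $t_+$ for the $z_j$. These paths meet only at $t=1$, and lie in $\mathrm{Re}\,t>0$. Denote the spaces of $K$ by $\cJ_{I,J}$, where $I$ indexes the first family and $J$ the second. Then $\cJ_{I,\emptyset}=\cJ_I(m)$. Put
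$$\textstyle P_-=t_-^m\prod_{i\in I}l_i(t_-)^{N_i},\qquad P_+=\prod_{j\in J}l_j(t_+)^{d_j}.$$
Let $\pi_\pm\in\bR^2_{>0}$ be the modulus of $P_\pm$ at $t_\pm=-1/R$. This is the point $t=0$ for $P_+$, and the point $t=\infty$ for $P_-$. We have $\log\pi_\pm=O(\log R)$.

We now modify $P_-P_+$ so that it resembles $P_-$ at one end and $\eps^cP_+$ at the other. Fix a smooth function $\Lambda_0:\bP^1\to\bC$ which equals $t/(1+t)$ outside the disc $|t+1|\le1/4$. Put $L=\frac12\log R$ and
$$\Lambda(t)=\frac1L\int_0^L\Lambda_0(\exp(-s)\,t)\,ds,\qquad
P=P_-\,P_+\cdot(\eps^c/\pi_-)^{\Lambda(t)}\,\pi_+^{-\Lambda(1/t)}.$$
Directly from the definition, $L\Lambda=\min(L,\log^+|t|)+O(1)$ and $Lt\,\db\Lambda=O(1)$. Moreover $L\Lambda=O(|t|)$ for $|t|\le1/2$, and $L(1-\Lambda)=O(R^{1/2}/|t|)$ for $|t|\ge2R^{1/2}$.

Consequently $\beta=\db P/P$ is smooth, satisfies $t\beta=O(1)$, and is supported in the interior of
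$$\Sigma=\{t\mid\tfrac12R^{-1/2}\le|t|\le2R^{1/2},\ |\arg(-t)|\le\pi/4\}.$$
Also, for fixed $r_0>0$, there are constants $u_\pm\in(S^1)^2$ such that
\begin{equation}\label{eqEnds}
P/P_-=u_-+o(1)\ \text{ on }|t_-|\ge r_0,\qquad P/P_+=\eps^cu_++o(1)\ \text{ on }|t_+|\ge r_0.
\end{equation}

On $\Sigma$ we have $|t_\pm|\asymp(1+|t|^{\pm1})/R$ and $|l_j(t_\pm)|\asymp\al_j+|t_\pm|$. With $y=\min(1,|\log|t||/L)$, this gives
$$|P|\asymp\pi_-^{1-y}\,\eps^{yc}\,|P_+|\ \text{ if }|t|\ge1,\qquad|P|\asymp|P_-|\,\pi_+^{1-y}\ \text{ if }|t|\le1.$$
All the degrees $N_i,d_j$ here are multiples of $c$. So $-\log|P|$ lies within distance $O(1)$ of $\Gamma$ on $\Sigma$. Since $\pi_-\le R^{-m}$ and $R\ge\eps^{-2}$, the first component of $P$ is $O(\eps|t|R^{-1/2})$ for $|t|\ge1$, and $O(1/(R|t|))$ for $|t|\le1$.

Consider the following closed subset of the Banach space of continuous maps $\Sigma\to\bC^n$. It depends on the marked points through $P$:
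$$\Omega=\{\varphi\mid|\varphi(t)|\le\rho\text{ and }F(\varphi(t))/P(t)\in\Theta\text{ for all }t\in\Sigma\}.$$
For small $\eps$, Lemma \ref{lemGrad} applies to all values of all $\varphi\in\Omega$. Put $V=\sigma(\varphi)\beta$, extended by zero outside $\Sigma$. Then
\begin{equation}\label{eqV}
tV=O\big((\eps|t|R^{-1/2})^\delta\big)\ \text{ for }|t|\ge1,\qquad tV=O\big((R|t|)^{-\delta}\big)\ \text{ for }|t|\le1.
\end{equation}

\subs{The Cauchy-Riemann equation.}
Let $\xi\in\bar\cJ_{I,J}$, where the bar again means that $U$ need not be a unit, and let $\varphi\in\Omega$. Put $D=(t-1)(1-t^{-1})^{\ell-1}\prod_Il_i(t_-)^\ell\prod_Jl_j(t_+)^\ell$, and define
\begin{equation}\label{eqx}
x(t)=D(t)\left(\sum\mathrm{Res}\,\frac{\xi(s)\,ds}{D(s)(t-s)}+\frac1\pi\int_\Sigma\frac{V(s)\,dA(s)}{D(s)(t-s)}\right).
\end{equation}
The sum is over the marked points which are not detached, and $dA$ is area measure. The map $x:\bC^*\to\bC^n$ is continuous, satisfies $\db x=V$, and has the jets prescribed by $\xi$ at these points. In particular $x(1)=0$.

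The map $x$ depends continuously on $(\xi,\varphi)$, locally uniformly in $t$. We need only check this when a point $a$ becomes detached. Compute its residue on a circle $|t_\pm-a|=\mathrm{const}\cdot|a|$, on which $\xi$ is bounded. The rays are distinct, so all the factors $l$ of $D$ are bounded below on this circle. If $t\to\infty$ at $a$, then $|D|\to\infty$ on the circle, while the integral of $|ds/(t-s)|$ stays bounded. If $t\to0$ at $a$, then $|D|$ stays bounded below and the length of the circle tends to $0$. In both cases the residue tends to $0$, as required.

Let $x_+$ be the part with non-negative powers of $t$ in the expansion of $x$ at $\infty$. Let $x_-$ be the part with non-positive powers in its expansion at $0$. We view $x_\pm$ as a polynomial in $t_\pm$. Take the classes of $x_-$ modulo $t_-^\ell\prod_Il_i^\ell$ and of $x_+$ modulo $t_+\prod_Jl_j^\ell$, and copy from $\xi$ the jets at the detached points. This gives multijets $\xi_-$ and $\xi_+$, lying in the bundles $\cE$ of $K_-$ and $K_+$.

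By Cauchy's formula, $x-x_+$ tends to $0$ at $t=\infty$ and $x-x_-$ tends to $0$ at $t=0$, locally uniformly in the parameters. So $\xi_\pm$ depends continuously on $(\xi,\varphi)$. Counting degrees in (\ref{eqx}) shows that $x_\pm$ is the Hermite interpolant of $\xi_\pm$. It is therefore given by a residue formula like (\ref{eqx}), which does not involve $R$. By the argument above, $x_\pm$ is a continuous function of $\xi_\pm$, locally uniformly in $t_\pm$.

Let $\cA$ be the closed set of pairs $(\xi,\varphi)$ with $\omega(\xi_-)\ge\kappa_-$ and $\omega(\xi_+)\ge\kappa_+$. On $\cA$, the $x_\pm$ range over compact families of entire functions of $t_\pm$ which do not depend on $R$. The function
$$G=x-\big(x_+-x_+(-1/R)\big)-\big(x_--x_-(-1/R)\big)$$
is continuous on $\bP^1$, with $G(\infty)=x_+(-1/R)$ and $G(0)=x_-(-1/R)$. On $\Sigma\cup\{1\}$ we have $x=G+o(1)$, so $G(1)=o(1)$. Since $\db G=V$,
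$$G(t)-G(t')=\frac1\pi\int_\Sigma sV(s)\left(\frac{\bar s}{t-s}-\frac{\bar s}{t'-s}\right)\frac{dA(s)}{|s|^2}.$$
By (\ref{eqV}), both the supremum of $|sV|$ and its integral against $dA/|s|^2$ are $O(\eps^\delta)$. So $G(t)-G(1)=O(\eps^\delta)$ for all $t$. For $(t,t')=(0,1)$ the kernel is $O(1/(1+|s|))$, so $G(0)-G(1)=O(R^{-\delta/2})$. Finally, $G(t)-G(\infty)=O(R^{1/2}/|t|)$ for $|t|\ge4R^{1/2}$, and similarly near $0$. For small $\eps$ and large $R$, we conclude that on $\cA$
\begin{equation}\label{eqG}
\begin{gathered}
|x|\le\rho/2\ \text{ on }\Sigma,\qquad|x_+(0)|\le\rho/2,\qquad x_-(0)=o(1),\\
x-x_\pm=o(1)\ \text{ uniformly on }|t_\pm|\ge r_0,\ \text{ for each fixed }r_0>0.
\end{gathered}
\end{equation}

\begin{lemma}\label{lemKey}
If $R$ is large, every $(\xi,\varphi)\in\cA$ with $\varphi=x|_\Sigma$ satisfies:
\begin{enumerate}[label=(\alph*)]
\item $\xi\in\cJ_{I,J}$;
\item $\psi(\xi_-)<\eta_-$ and $\psi(\xi_+)<\eta_+$;
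\item on $\Sigma$, we have $|\varphi|<\rho$, and $F(\varphi)/P$ lies in the interior of $\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $x$ is locally of class $W^{1,4}$, so the chain rule applies and gives $\db F(x)=dF(\sigma(x)\beta)=F(x)\beta$. Also $\db P=P\beta$, and $P$ divides $F(x)$ at the marked points. Hence $U=F(x)/P$ is holomorphic on $\bC^*$.

Take any sequence of such pairs with $R\to\infty$. It suffices to prove (a)--(c) along a subsequence. We may assume that $\xi_\pm$, $x_\pm$ and $u_\pm$ converge. Choose $r_0$ smaller than the modulus of every non-zero limit of a marked point, in its coordinate $t_\pm$. By (\ref{eqEnds}) and (\ref{eqG}), $U$ is bounded on the two circles $|t_\pm|=r_0$. By the maximum principle it is bounded between them. Cauchy's estimates for its Laurent coefficients then give, between the circles,
\begin{equation}\label{eqU}
|U(t)-U_0|\le C(|t|+|t|^{-1})/R+o(1).
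\end{equation}
Here $C$ does not depend on $R$, and $U_0\in\bC^2$ is the limit of the constant coefficient along a subsequence.

Pass to the limit on $0<|t_\pm|<r_0$. We obtain $F(x_\pm)=P_\pm U_\pm$ for the limit objects, with $U_\pm$ holomorphic on the whole disc, and
$$|U_-(0)|=|U_0|,\qquad|U_+(0)|=\eps^c|U_0|.$$
At the marked points which do not tend to $t_\pm=0$, the jets of $\xi$ and $\xi_\pm$ have the same limit, by (\ref{eqG}). So the divisibility conditions hold there too. Since $x_-(0)\to0$, the limit of $\xi_-$ lies in $\bar\cJ_I(m)$. It has $\omega\ge\kappa_-$, so it lies in $\cJ_I(m)$.

By choice (ii), $U_0$ is now in the interior of $\Theta$. Together with (\ref{eqG}) and (\ref{eqU}), this proves (c). It also shows that the limit of $\xi_+$ lies in $\bar\cJ_J(0)$, and hence in $\cJ_J(0)$. This proves (b).

At the marked points which tend to $t_\pm=0$, the value of $U$ tends to $U_0\in(\bC^*)^2$, by (\ref{eqU}). At the others, the limit jet has exactly the required contact order. This proves (a).
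\end{proof}

\subs{Proof of Theorem \ref{thmVan}.}
Fix a large $R$. On $\cA$ the multijet $\xi$ is bounded, and the functions $G$ are bounded and equicontinuous. So the maps $x|_\Sigma$ lie in a compact set. Conditions (a)--(c) are open. Hence there is $\tau>0$ such that they hold at all points of $\cA$ with $\|\varphi-x|_\Sigma\|\le2\tau$.

Using a partition of unity on $\Sigma$, choose a bounded linear operator $\Pi$ with finite-dimensional image $W$ such that $\|\Pi x-x|_\Sigma\|\le\tau$ on $\cA$. We use the same $R,\tau,\Pi$ for all $I,J$. Let $S^W$ be the ball of radius $\tau$ in $W$ modulo its boundary. Define
$$\Delta:\cJ_{I,J}^+\wedge W^+\to\cN_{-,I}^+\wedge\cN_{+,J}^+\wedge S^W,\qquad(\xi,\varphi)\mapsto(\xi_-,\ \xi_+,\ \varphi-\Pi x)$$
on the set where $(\xi,\varphi)\in\cA$, $\varphi\in W$ and $\|\varphi-\Pi x\|\le\tau$. Send all other points to the point at infinity.

By (a), this set is a compact subset of $\cJ_{I,J}\times W$. By (b), the formula takes values in the stated target. By (c), every boundary point of the set satisfies $\omega(\xi_-)=\kappa_-$, or $\omega(\xi_+)=\kappa_+$, or $\|\varphi-\Pi x\|=\tau$. So $\Delta$ is continuous.

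A detached point does not enter $P$ or $x$, and its jet is copied. Hence the maps $\Delta$ commute with all face maps. Multiplying chains by the fundamental cycle of $W$, and using the Eilenberg-Zilber theorem, we obtain
$$\Delta_*:H(K)\to H(\tilde K_-)\otimes H(\tilde K_+).$$
The composite $(1\otimes\deg)\Delta_*$ involves only the terms with $J=\emptyset$. So it is the composite of (\ref{eqOnto}) with the map $H(K_-)\to H(\tilde K_-)$ induced by $(\xi,\varphi)\mapsto(\xi_-,\varphi-\Pi x)$. We claim that this last map is $\iota$.

Let $J=\emptyset$. Then $x_+$ is constant, and (\ref{eqG}) holds without assuming a bound on it. So the condition on $\omega(\xi_+)$ is automatic and can be dropped. Replace $\Lambda$ by $\vartheta\Lambda$ in the definition of $P$, with $0\le\vartheta\le1$. This replaces $y$ by $\vartheta y$ in the estimate for $|P|$, so (\ref{eqV}) and (\ref{eqG}) remain valid. Lemma \ref{lemKey} also remains valid, uniformly in $\vartheta$, without its assertion on $\xi_+$. Indeed, $U$ is now holomorphic at $t=\infty$, so the circle $|t_-|=r_0$ suffices to bound it. We take $R,\tau,\Pi$ suitable for this family too. We obtain a homotopy which commutes with the face maps.

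At $\vartheta=0$ we have $P=P_-$ and $V=0$. So $x=x_-$ does not depend on $\varphi$, and $\xi_-=\xi$. On $\Sigma$ we have $t_-=o(1)$. By choice (ii), $x|_\Sigma$ therefore satisfies (c) whenever $\omega(\xi)\ge\kappa_-$. Having taken $\tau$ small enough, the condition $\varphi\in\Omega$ is then automatic. So the map is $(\xi,\varphi)\mapsto(\iota(\xi),\varphi-\Pi x)$. Scaling $\Pi x$ to zero proves the claim.

By (\ref{eqOnto}), lift $\mathbf y$ to $\hat{\mathbf y}\in H(K)$. Then $(1\otimes\deg)\Delta_*\hat{\mathbf y}=\iota(\mathbf y)$, which is non-zero by choice (i). This contradicts choice (iv). \qed

\section{Non-archimedean zeta functions}\label{secZeta}

\begin{proof}[Proof of Theorem \ref{thmFG}]
Choose an open convex cone around $c$ which contains no slope, and a primitive vector $c'$ in it with $[c']\ne[c]$. Take the resolution of Section \ref{secZero} for $c'$, with divisors $E_1,\ldots,E_p$ in the direction $c'$. Let $\mathfrak b\subset\bQ[w]$ be the ideal generated by the $w_i$ with $[N_i]\ne[c]$. By the graded Nakayama lemma, it suffices to show that $A/\mathfrak bA$ has finite dimension.

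Suppose that it does not. By Proposition \ref{propFG}, there is a prime $\mathfrak q\supset\mathfrak b$ with $A_{\mathfrak q}\ne0$ which omits some generator $w_0$. Necessarily $[N_0]=[c]$. Put $H_j=\bigoplus_mHK(m;w_1,\ldots,w_j)$, so that $H_0=A$. By (\ref{eqLES}), there are exact sequences of $\bQ[w]$-modules
$$H_{j-1}\xrightarrow{w_j}H'_{j-1}\to H_j\to H_{j-1},$$
where $H'_{j-1}\subset H_{j-1}$ is the part in degrees $N_j+\bN^2_{>0}$. So all $H_j$ are finitely generated. The modules $H'_{j-1}$ and $H_{j-1}$ agree after inverting $w_0$, and $w_j\in\mathfrak q$. By Nakayama's lemma and induction, $(H_p)_{\mathfrak q}\ne0$.

Hence some homogeneous element of $H_p$, of degree $m_0$ say, is killed by no power of $w_0$. So $H_p$ is non-zero in all degrees $m_0+kN_0$. For large $k$ these lie in the chosen cone, which contradicts Theorem \ref{thmVan} for $c'$.
\end{proof}

We return to an arbitrary tuple $F$, and prove a statement which covers both parts of Theorem \ref{thmMain}.

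\begin{theorem}\label{thmTrace}
For either kind of trace, the product
$$Z_{F,x}(T)\prod_{[N_i]\in\Sl(F,x)}(1-q^{-\nu_i}T^{N_i})$$
is a polynomial in $T$.
\end{theorem}
\begin{proof}
Take $x=0$ and work over an algebraically closed coefficient field. By (\ref{eqZ}), it suffices to show that $Z_{F,0}$ has no pole along $\{T^c=\zeta\}$, where $\zeta\ne0$ and $c$ is primitive with $[c]\notin\Sl(F,0)$. We may assume $r\ge2$.

Suppose first that $F$ is a pair with a common zero locus. By Theorem \ref{thmFG}, the ordinary Koszul complex of the module $A$ on the $w_i$ with $[N_i]\ne[c]$ has finite-dimensional homology. By Proposition \ref{propFG}, it is a complex of mixed Hodge structures, or of Galois modules. Taking traces on its dual shows that $Z_{F,0}\prod_{[N_i]\ne[c]}(1-q^{-\nu_i}T^{N_i})$ is a polynomial. Since $Z_{F,0}$ does not depend on the resolution, this settles the case of such pairs.

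In general, let $F'=(f^a,f^b)$ with $a,b\in\bN^r_{>0}$. This is a pair with a common zero locus, and $Z_{F',0}(S_1,S_2)$ is obtained from $Z_{F,0}$ by the substitution $T_j=S_1^{a_j}S_2^{b_j}$. The map $(s_1,s_2)\mapsto s_1a+s_2b$ sends $W^\sharp_{F'}$ into $W^\sharp_F$. By Theorem \ref{thmKnown}, every slope of $F'$ therefore has the form $[a\cdot c':b\cdot c']$ with $[c']\in\Sl(F,0)$.

Put $u=(b\cdot c)a-(a\cdot c)b$. The map $(a,b)\mapsto u$ is dominant onto $c^\perp$. Suppose that $\{T^c=\zeta\}$ is a pole, and write $Z_{F,0}$ as a reduced fraction. The numerator restricts to a non-zero Laurent polynomial on $\{T^c=\zeta\}$. Choose $a,b$ such that $u$ takes distinct values on its exponents, which are defined modulo $c$, and such that $u\cdot c'\ne0$ for all $[c']\in\Sl(F,0)$.

The first condition ensures that the numerator does not vanish identically on any translate of the one-parameter subgroup $u$ inside $\{T^c=\zeta\}$. So $Z_{F',0}$ has a pole along $\{S_1^{a\cdot c}S_2^{b\cdot c}=\zeta\}$. The second condition ensures that $[a\cdot c:b\cdot c]\notin\Sl(F',0)$. This contradicts the case of pairs.
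\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
(1) Use the trace (W). The polynomial of Theorem \ref{thmTrace} has degree bounded independently of $q$, and its coefficients are Laurent polynomials in $q^{1/2}$. Substitute $q=\exp(h)$ and $T_j=q^{-s_j}$. The polynomial becomes a power series in $h$ whose coefficients are polynomials in $s$. By (\ref{eqZ}), $Z_{F,x}$ tends to $\ztop_{F,x}(s)$ as $h\to0$. Comparing the lowest powers of $h$ shows that
$$\textstyle\ztop_{F,x}(s)\prod_{[N_i]\in\Sl(F,x)}(N_i\cdot s+\nu_i)$$
is a polynomial. The global function $\ztop_F$ is an integer linear combination of $1$ and of finitely many local ones, by additivity of the Euler characteristic.

(2) Fix a resolution over $k$ and a prime $l$. Stratify $\mathbb A^n_k$ by smooth subvarieties on which all the sheaves $R^j(\mu|_{E_I^\circ})_!\bQ_l$ are lisse. After discarding finitely many primes, this situation spreads out over the ring of integers, and the resolution has good reduction.

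Let $\bK$ lie over one of the remaining primes, and extend $k\subset\bC$ to an embedding $\bK\subset\bC$. By Hensel's lemma, each residue class $\bar x$ has a lift $x\in\cO_\bK^n$ in the same stratum. Use the trace (G) over $\bK$, with $g$ a lift of the geometric Frobenius. Then $q$ is the size of the residue field, and $[E_I^\circ\cap\mu^{-1}(x)]$ counts the points over $\bar x$ on the reduction of $E_I^\circ$. By Denef's formula \cite[Theorem 3.1]{Den}, whose proof applies unchanged to tuples, the integral over the class $\bar x$ is the right side of (\ref{eqZ}) at $T_j=q^{-s_j}$. It is constant if $f(x)\neq0$. Otherwise Theorem \ref{thmTrace} applies. Finally, $Z^\bK_{F,\Phi}$ is a linear combination of these integrals.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMC}]
Let $H=\{N_i\cdot s+\nu_i=0\}$ be a polar hyperplane, and let $c$ be the primitive vector in the direction $N_i$. Then $\Exp(H)=\{t^c=\zeta\}$ with $\zeta^N=1$. By Theorems \ref{thmMain} and \ref{thmKnown}, $S(F)$ has a component $\{t^c=\zeta'\}$. We have $S(F)\subset\bigcup_j\{t^{N_j}=1\}$ by \cite[Theorem 1.3]{BLSW}, so $\zeta'^N=1$. This proves (1).

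For (2), note that $\ztop_{f^b,x}(s)=\ztop_{F,x}(sb)$. So $s_0b$ lies on such an $H$, and $\lambda=e^{2\pi is_0}$ satisfies $\lambda^{b\cdot c}=\zeta$. The roots of unity of order dividing a power of $N$ form a divisible group. Choose $u$ in it with $u^{b\cdot c}=\zeta'/\zeta$. Then $((\lambda u)^{b_j})_j\in S(F)$. By \cite[Proposition 3.31]{Bud15}, this means that $\lambda u$ is a monodromy eigenvalue of $f^b$.
\end{proof}

\section{Examples}\label{secEx}

\begin{example}
Let $F=(x^2y,xy^2)$. The slopes at the origin are $(2,1)$ and $(1,2)$. The locus $\cX_{m,0}$ is non-empty exactly when $m=k_1(2,1)+k_2(1,2)$ with integers $k_1,k_2\ge1$. For $c=(1,1)$, blowing up the origin gives a single operator $w$ in the direction $c$, of degree $(3,3)$. Theorem \ref{thmVan} says that $w:A_m\to A_{m+(3,3)}$ is bijective when $m$ lies strictly between the two slopes. For $m=(2,1)$ the source is zero and the target is not. So the hypothesis on the cone cannot be dropped.
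\end{example}

\begin{example}
Let $F=(x^2z-y^3,z)$. Its slopes are $(1,0)$, $(0,1)$ and $(1,1)$, by \cite[Example 7.1]{BSZ}. Blowing up the origin produces the candidate $3s_1+s_2+3=0$. By Theorem \ref{thmMain}, neither this hyperplane nor any other of slope $(3,1)$ is polar, for the topological zeta function or for the Igusa zeta function at almost any prime. There is no need to complete the resolution or to compute a residue.
\end{example}

\end{document}
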